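\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{maincorollary*}{Main Corollary}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Rate of convergence]{A sharp convergence exponent for the
  hydrodynamic limit of asymmetric exclusion in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study the nearest neighbour asymmetric exclusion process on
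  $\Z^d$, $d\ge5$, with drift along a coordinate axis, and estimate its
  distance from the entropy solution of the Burgers equation. For
  initial profiles of bounded variation with values away from $0$ and
  $1$, the $L^1$ error at lattice spacing $1/N$ is
  $\cO(N^{-1/2}\log^{10}N)$, both before and after shocks form. The
  exponent $1/2$ is optimal. If the profile varies only in the drift
  direction, the error in the integrated density is
  $\cO(N^{-1}\log^{20}N)$, with no regularity assumption.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The subject of this paper is the speed at which the asymmetric simple
exclusion process approaches the solution of
\begin{equation}\label{eq:main}
  \begin{cases}
    u_t+f(u)_{\xi_1}=0, & t>0,\ \xi\in\R^d,\\
    u(0,\xi)=u_0(\xi), & \xi\in\R^d,
  \end{cases}
  \qquad f(u)=u(1-u).
\end{equation}
In this process each site of $\Z^d$ holds at most one particle. A
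particle tries to jump by $e_1$ at rate $1+q$, by $-e_1$ at rate $q$,
and by each of $\pm e_2,\dots,\pm e_d$ at rate $\gamma$. Jumps to
occupied sites are suppressed. The numbers $q\ge0$ and $\gamma>0$ are
arbitrary but fixed, so the asymmetry is not weak and no artificial
viscosity is added. This is the basic model of a lattice gas driven by
an external field, see \cite{KL,Liggett}.

Solutions of \eqref{eq:main} develop shocks, and the relevant weak
solution is the \emph{entropy solution} of Kru\v{z}kov
\cite{Kruzkov}. It is the limit of the particle density when space and
time are both rescaled by a large factor $N$. In one dimension, results
of this type are due to Rost \cite{Rost}, Andjel and Vares \cite{AV}
and Bahadoran \textit{et al}.~\cite{BGRS}, among others. The theorem in
all dimensions is due to Rezakhanlou \cite{Reza}. His proof uses
compactness and gives no rate.

Much finer information is available while the solution is smooth,
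mainly through the relative entropy method of Yau \cite{Yau}. For
$d\ge3$, Esposito, Marra and Yau \cite{EMY} derived the viscous Burgers
equation for small perturbations of equilibrium, and Landim, Olla and
Yau \cite{LOY} identified the correction of order $1/N$ to
\eqref{eq:main}. Jara and Menezes \cite{JM} obtained optimal rates for
weak asymmetry. In one dimension fluctuations are also understood in
the presence of shocks and rarefactions, see Ferrari and Fontes
\cite{FF}, Johansson \cite{Johansson} and Bal\'azs and Sepp\"al\"ainen
\cite{BS}. These works use exact formulas or the ordering of particles
on a line.

For $d\ge2$ we know of no published \emph{rate of convergence} that
remains valid after shocks have formed. Marahrens, Menegaki and Mouhot
\cite{MMM} review the quantitative theory of hydrodynamic limits, point
out that it relies on the regularity of the limit, and leave shocks as
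an open direction. The natural guess is $N^{-1/2}$, which is
Kuznetsov's rate \cite{Kuznetsov} for monotone difference schemes. The
difficulty is that the mean density does not solve a closed scheme,
since the mean current involves correlations.

We prove that this guess is correct, up to logarithms, when $d\ge5$. If
$u_N$ denotes the rescaled mean density, then
\begin{equation*}
  \norm{u_N(t)-u(t)}_{L^1(\R^d)}\le CN^{-1/2}\log^{10}N,
  \qquad t\le T,
\end{equation*}
for data of bounded variation which stay away from $0$ and $1$. The
same bound holds locally for the empirical density, with high
probability. We do not treat $d=2,3,4$, or drifts that are not parallel
to an axis.

The proof reduces the problem to planar data. For such data we derive
an exact balance law for the entropy of one layer of the lattice,
conditioned on all layers to its left. Its density and flux differ from
their macroscopic counterparts by amounts which are controlled by the
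entropy production nearby. This step builds on the entropy method of
Guo, Papanicolaou and Varadhan \cite{GPV}, on its localization by Fritz
\cite{Fritz}, and on a dyadic replacement of products by block
averages like that of Gon\c{c}alves and Jara \cite{GJ}. We then use the
fact that one entropy suffices for a strictly concave flux, due to
Panov \cite{Panov} and to De Lellis, Otto and Westdickenberg
\cite{DOW}. In particular, the idea of testing the entropy inequality
with a function of the primitive of the solution comes from \cite{DOW};
a quantitative version was given by Lamy and Otto \cite{LO}. Finally we
interpolate between a weak norm and the total variation, as Nessyahu
and Tadmor \cite{NT} did for difference schemes.

Section~\ref{sec:prelim} contains the definitions, the basic properties
of the equation and of the process, and the statement of the results.
These are proved in Section~\ref{sec:proof}. In
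Section~\ref{sec:example} we show by an example that the exponent is
optimal.

\section{Preliminaries}\label{sec:prelim}
Since the flux in \eqref{eq:main} points along $e_1$, the entropy
solution is found by solving the one-dimensional problem on each line
parallel to $e_1$. We need the following classical facts, see
\cite{Kruzkov} and \cite[Sections 3.3--3.4]{Evans}.

\begin{theorem}\label{thm:entropy}
  The solution operator of \eqref{eq:main} is an $L^1$ contraction and
  does not increase the total variation. In one dimension, let $U_0$ be
  a primitive of $u_0$ and put
  \begin{equation}\label{eq:hopflax}
    U(t,\xi)=\max_{\xi'\in\R}
    \Bigl\{U_0(\xi')-\frac{(\xi'-\xi+t)^2}{4t}\Bigr\}.
  \end{equation}
  Then $U$ is Lipschitz continuous, \eqref{eq:hopflax} defines a
  semigroup, and $U_\xi$ is the entropy solution.
\end{theorem}

Set $n=d-1$. We consider the process on $\Z\times\Gamma$, where
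$\Gamma$ is either $\Z^n$ or a discrete $n$-dimensional torus with
equal sides. Sites are written $x=(k,z)$, and $\{k\}\times\Gamma$ is
called layer $k$. For a configuration $\eta\in\{0,1\}^{\Z\times\Gamma}$
and a bond $b$, let $\eta^b$ be the result of exchanging the values at
the two ends of $b$. The generator is
\begin{equation*}
  \cL F(\eta)=\sum_b c_b(\eta)\bigl(F(\eta^b)-F(\eta)\bigr),\qquad
  c_b=
  \begin{cases}
    q+\eta_x(1-\eta_{x+e_1}), & b=\{x,x+e_1\},\\
    \gamma, & b\text{ transversal}.
  \end{cases}
\end{equation*}
We construct the process from Poisson clocks. These produce exchanges
at rates $q$ and $\gamma$, and attempted jumps by $e_1$ at rate $1$.
The construction preserves the order of configurations. The homogeneous
Bernoulli measures are invariant, and the adjoint $\cL^*$ with respect
to any of them generates the process with reversed drift
\cite[Chapter VIII]{Liggett}.

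The initial occupation variables will always be independent. We write
$\rho_x(t)=\E\eta_x(t)$, and $p_t$ denotes the transition kernel of the
random walk on $\Gamma$ which jumps to each neighbour at rate $\gamma$.
Throughout, $\delta\in(0,1/2)$ is fixed.

\begin{lemma}\label{lem:facts}
  \textup{(i)} If two copies of the process use the same clocks and
  initially differ only at $(k,z)$, then at time $t$ they differ at a
  single site $X_t$. Its transversal component has law $p_t(\cdot-z)$.
  Its first component is at distance $r$ or more from $k$ with
  probability at most $e^{Ct-r}$.

  \textup{(ii)} The mean densities of any two copies satisfy
  \begin{equation}\label{eq:contraction}
    \sum_k\bigl|\rho_{(k,z)}(t)-\rho'_{(k,z)}(t)\bigr|\le
    \sum_{z'}p_t(z-z')\sum_k\bigl|\rho_{(k,z')}(0)-\rho'_{(k,z')}(0)\bigr|.
  \end{equation}

  \textup{(iii)} If $\delta\le\rho_x(0)\le1-\delta$ for all $x$, then
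  the conditional mean of $\eta_x(t)$, given the values at time $t$ on
  any set of other sites, lies in $[\delta,1-\delta]$.
\end{lemma}

\begin{proof}
  The discrepancy $X_t$ follows every transversal exchange at its
  position, whatever the surrounding configuration. It makes
  longitudinal steps at rate at most $2(1+q)$. This gives (i). For
  (ii), couple the initial variables optimally at each site, pass from
  one configuration to the other one site at a time, and use (i).

  For (iii), first work on a torus which is finite in all directions.
  The density of the initial law with respect to the Bernoulli measure
  with mean $\delta$ is an increasing function of $\eta$. It evolves by
  $e^{t\cL^*}$, which preserves increasing functions. Hence
  $\Prob(\eta_x(t)=1,\,\mathcal A)\ge\delta\,\Prob(\mathcal A)$ for
  every cylinder event $\mathcal A$ at time $t$ not involving $x$. This
  inequality survives the infinite volume limit. The upper bound is
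  proved in the same way.
\end{proof}

Taking $\rho'$ to be a translate of $\rho$ in \eqref{eq:contraction},
we see that the total variation of the mean density never exceeds its
initial value. For planar data the same holds on each line.

The next lemma is the only place where the dimension is used. For a
finite set $B$, let $\omega(B)$ be the average of
$\eta_x(t)-\rho_x(t)$ over $x\in B$.

\begin{lemma}\label{lem:conc}
  Let $d\ge5$, $N\ge3$ and $t\le N$, and assume that $\Gamma$ has side
  at least $N$. For every $K$ there is $C=C(K,d,q,\gamma)$ such that,
  for all cubes $B$ of side $m\le N$,
  \begin{equation*}
    \Prob\bigl(\abs{\omega(B)}>Cm^{-1}\log N\bigr)\le N^{-K}.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $G(\eta)$ be the average of $\eta$ over $B$ and
  $G_s=e^{s\cL}G$. Changing $\eta_x$ changes $G_s$ by at most
  $m^{-d}P_x(s)$. Here $P_x(s)$ is the supremum, over all initial
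  configurations, of the probability that a discrepancy started at $x$
  is in $B$ at time $s$.

  Let $x=(k,z)$, and let $P^\perp_z(s)$ be the probability that the
  walk started at $z$ lies in the transversal projection of $B$ at time
  $s$. Then $\sum_zP^\perp_z=m^n$. Since $n\ge4$ and
  $p_s\le Cs^{-n/2}$ for $s\le N$, we also have
  $P_z^\perp(s)\le C\vartheta_s$, where $\vartheta_s=(1+s/m^2)^{-2}$.
  If $r_k$ is the distance from layer $k$ to $B$,
  Lemma~\ref{lem:facts}(i) gives
  \begin{equation*}
    \sum_xP_x(s)^2\le\sum_zP_z^\perp(s)
    \sum_k\min\bigl\{C\vartheta_s,e^{Cs-r_k}\bigr\}
    \le Cm^n(m+s)\vartheta_s,
  \end{equation*}
  where we used $\log(1/\vartheta_s)\le2s$. The martingale
  $s\mapsto G_{t-s}(\eta(s))$ therefore has predictable quadratic
  variation at most
  \begin{equation*}
    Cm^{n-2d}\int_0^N(m+s)\vartheta_s\,ds\le Cm^{2-n}\log N
    \le Cm^{-2}\log N=:V.
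  \end{equation*}
  Its jumps are at most $2m^{-d}$. By Bernstein's inequality for
  martingales \cite[Lemma 2.1]{vdG}, its total increment exceeds
  $\lambda$ in modulus with probability at most
  $2\exp(-\lambda^2/(2V+4m^{-d}\lambda))$.

  Its initial value $G_t(\eta(0))$ is a function of independent
  variables, and the squares of their influences sum to at most
  $Cm^{n-2d}(m+t)\vartheta_t\le CV$. By the bounded differences
  inequality \cite{McDiarmid}, it deviates from its mean by more than
  $\lambda$ with probability at most $2\exp(-\lambda^2/(CV))$. It
  remains to take for $\lambda$ a large multiple of $m^{-1}\log N$.
\end{proof}

We assume that the initial profile satisfies
\begin{equation}\label{eq:data}
  \delta\le u_0\le1-\delta,\qquad
  u_0-\rho_*\in BV(\R^d)\text{ has compact support},
\end{equation}
for some constant $\rho_*$. For $x\in\Z^d$ let
$I_x=N^{-1}(x+(-1,0]^d)$, and let $\rho_x(0)$ be the average of $u_0$
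over $I_x$. The rescaled mean density is
\begin{equation*}
  u_N(t,\xi)=\E\eta_x(Nt)\quad\text{for }\xi\in I_x.
\end{equation*}
We also partition $\Z^d$ into cubes of side $\lceil\sqrt N\rceil$. For
$\xi\in I_x$, the empirical density $\hat u_N(t,\xi)$ is the average of
$\eta(Nt)$ over the cube containing $x$.

We can now state the error estimate.

\begin{maintheorem*}
  Let $d\ge5$, $T>0$, assume \eqref{eq:data}, and let $u$ be the
  entropy solution of \eqref{eq:main}. There is a constant $C$,
  depending only on $d$, $q$, $\gamma$, $T$ and $u_0$, such that for
  all $N\ge3$ and $t\le T$,
  \begin{equation*}
    \norm{u_N(t)-u(t)}_{L^1(\R^d)}\le CN^{-1/2}\log^{10}N.
  \end{equation*}
  Moreover, if $\Omega\subset\R^d$ is bounded and $C$ is allowed to
  depend on $\Omega$, then
  \begin{equation*}
    \Prob\Bigl(\norm{\hat u_N(t)-u(t)}_{L^1(\Omega)}>
    CN^{-1/2}\log^{10}N\Bigr)\le N^{-10}.
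  \end{equation*}
\end{maintheorem*}

For planar data the proof gives first order accuracy, up to logarithms,
in a weaker norm. The constant does not depend on the variation of the
data.

\begin{maincorollary*}
  Let $d\ge5$, and let $u_0=u_0(\xi_1)$ be any measurable function with
  values in $[\delta,1-\delta]$. There is a constant
  $C=C(d,q,\gamma,\delta,T)$ such that for all $N\ge3$, $t\le T$ and
  all bounded intervals $\mathcal I$,
  \begin{equation*}
    \Bigl|\int_{\mathcal I}\bigl(u_N(t,\xi_1)-u(t,\xi_1)\bigr)\,d\xi_1\Bigr|
    \le CN^{-1}\log^{20}N.
  \end{equation*}
\end{maincorollary*}

This agrees with the picture of the process as a viscous approximation
with viscosity $1/N$. Indeed, for quadratic Hamilton--Jacobi equations
with viscosity $\epsilon$, the optimal error is of order
$\epsilon\abs{\log\epsilon}$, see Chaintron and Daudin \cite{CD}.

\section{Proof of the main theorem}\label{sec:proof}
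Most of the work concerns planar data, which we treat in lattice
units. Fix a large $N$, put $\ell=\log N$, and consider times
$0\le t\le N$. Let $\Gamma$ be a torus of side at least $N$. Assume that
$\rho_{(k,z)}(0)=\rho_k(0)\in[\delta,1-\delta]$, with
$\rho_k(0)=\rho_*$ for all but finitely many $k$. The law of the
process is then invariant under transversal translations. Up to and
including Lemma~\ref{lem:planar}, all constants depend only on $d$,
$q$, $\gamma$ and $\delta$.

For $x=(k,0)$ define the current and its mean by
\begin{equation*}
  j_k=\eta_x(1-\eta_{x+e_1})+q(\eta_x-\eta_{x+e_1}),\qquad J_k=\E j_k,
\end{equation*}
so that $\dot\rho_k=J_{k-1}-J_k$. Let $W(t,\cdot)$ be the continuous
function with slope $\rho_k(t)$ on $(k-1,k)$, normalized by
\begin{equation*}
  W(0,0)=0,\qquad W_t(t,k)=-J_k(t).
\end{equation*}
Let $U$ be given by \eqref{eq:hopflax} with $U_0=W(0,\cdot)$. Both
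functions are Lipschitz in $(t,\xi)$. Our aim is to prove that
$\abs{W-U}\le C\ell^{20}$.

We start with the entropy balance. Let $\nu$ be the Bernoulli measure
with mean $\rho_*$, and put
\begin{equation*}
  h(\rho)=\rho\log\frac\rho{\rho_*}+(1-\rho)\log\frac{1-\rho}{1-\rho_*},
  \qquad\text{so that}\quad h''=\frac1f\ge4.
\end{equation*}
Let $\Lambda_k$ be the union of the layers $k,k-1,\dots$, and let
$\cF_k$ be the $\sigma$-field generated by these sites at time
$t$. Write $Z_k$ for the density on $\cF_k$ of the law of $\eta(t)$
with respect to $\nu$. For bonds $b\subset\Lambda_k$ set
\begin{equation*}
  r^k_b=\frac{Z_k(\eta^b)}{Z_k(\eta)},\qquad
  D^k_b=\E\bigl[c_b\,(r_b^k-1-\log r^k_b)\bigr]\ge0,
\end{equation*}
and define
\begin{gather*}
  H_k=\frac{\E\log Z_k}{\abs\Gamma},\qquad
  D_k=\frac1{\abs\Gamma}\sum_{b\subset\Lambda_k}D^k_b,\\
  S_k=H_k-H_{k-1},\qquad \sigma_k=D_k-D_{k-1}.
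\end{gather*}

These quantities are finite. Indeed, the full density is
$Z=e^{t\cL^*}Z(0)$, where $Z(0)$ is a positive local function. So $Z$
is bounded above and below, is $C^1$ in time, and has summable single
site oscillations \cite[Theorem I.3.9]{Liggett}. The same is true of
$Z_k$ and $\log Z_k$, uniformly in $k$. We use these facts only to
justify differentiation and summation. They also show that
$\rho_k(t)\to\rho_*$ as $\abs k\to\infty$.

Since $r^k_b=\E[r^{k+1}_b\mid\cF_k]$, Jensen's inequality shows that
$D^k_b$ is nondecreasing in $k$. Hence $\sigma_k\ge0$ and, for $l>k$,
\begin{equation}\label{eq:superadd}
  \frac1{\abs\Gamma}\sum_{b\subset\Lambda_l,\ b\not\subset\Lambda_k}D^l_b
  \le\sum_{j=k+1}^l\sigma_j.
\end{equation}
We also have
\begin{equation}\label{eq:chi2}
  \E(r^k_b-1)^2\le CD_b^k.
\end{equation}
To see this, note that $\delta^2\le r^k_b\le\delta^{-2}$ by
Lemma~\ref{lem:facts}(iii), and that $r_b^k=1$ when the two values on
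$b$ agree. On at least one of the two remaining patterns,
$c_b\ge\min\{1,\gamma\}$. The map $\eta\mapsto\eta^b$ interchanges
these patterns and replaces $r_b^k$ by its reciprocal.

Let $\cG_k$ be generated by the sites of $\Lambda_k$ other than
$(k,0)$, and put $A_k=\E[\eta_{(k,0)}\mid\cG_k]$. We compute
$\abs\Gamma\dot H_k=\E\,\cL\log Z_k$ bond by bond. A bond
$b\subset\Lambda_k$ contributes
\begin{equation*}
  \E[c_b\log r^k_b]=-D_b^k+\E\bigl[c_b(\eta^b)-c_b(\eta)\bigr].
\end{equation*}
The last term is $0$ for a transversal bond, and $\rho_{j+1}-\rho_j$
for a bond joining layers $j$ and $j+1$. Changing $\eta_{(k,0)}$ from
$0$ to $1$ increases $\log Z_k$ by $h'(A_k)$, so each bond leaving
$\Lambda_k$ contributes $-\E[j_kh'(A_k)]$. Altogether,
\begin{equation*}
  \dot H_k=-D_k-\E[j_kh'(A_k)]+\rho_k-\rho_*.
\end{equation*}

We now recentre at an arbitrary density $c\in[\delta,1-\delta]$. Set
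\begin{gather*}
  a=f'(c),\qquad v_k=\rho_k-c,\qquad
  h_c(\rho)=h(\rho)-h(c)-h'(c)(\rho-c),\\
  S^c_k=S_k-h(c)-h'(c)v_k,\qquad Q^c_k=\E[j_kh_c'(A_k)]-v_k.
\end{gather*}
Subtracting the identities for $H_k$ and $H_{k-1}$, and using
conservation of mass, we obtain the exact balance law
\begin{equation}\label{eq:balance}
  \dot S^c_k+Q^c_k-Q^c_{k-1}=-\sigma_k.
\end{equation}
In the frame moving with speed $a$, the corresponding macroscopic flux
is
\begin{equation*}
  \psi_c(\rho)=f(\rho)h_c'(\rho)-(\rho-c)-ah_c(\rho),\qquad
  \psi_c'(\rho)=-2(\rho-c)h_c'(\rho).
\end{equation*}

To measure how far \eqref{eq:balance} is from being closed, let $I_N$
be the largest integer with $4^{I_N}\le N$, and define
\begin{equation}\label{eq:epsdef}
  \begin{gathered}
    g_{k,i}=\Bigl(2^{-i}\sum_{j=k+1}^{k+2^{i+2}}\sigma_j\Bigr)^{1/2},\\
    \eps_k=\min\Bigl\{1,\ \ell^2\min_{0\le I\le I_N}
    \Bigl(4^{-I}+\sum_{i=0}^Ig_{k,i}\Bigr)\Bigr\}.
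  \end{gathered}
\end{equation}

\begin{lemma}\label{lem:closure}
  There are numbers $0\le\iota_k\le C\eps_k$ such that
  \begin{gather}
    \abs{\rho_{k+1}-\rho_k}+\abs{J_k-f(\rho_k)}\le C\eps_k,
    \label{eq:cl1}\\
    0\le S^c_k-h_c(\rho_k)\le C\eps_k,\label{eq:cl2}\\
    \abs{Q^c_k-aS_k^c-\psi_c(\rho_k)}\le
    C\bigl(\abs{v_k}\eps_k+\eps_k^{3/2}\bigr)+\iota_{k+1}-\iota_k.
    \label{eq:cl3}
  \end{gather}
\end{lemma}

\begin{proof}
  Fix $k$, and drop it from $\cG_k$, $A_k$, $g_{k,i}$ and $\eps_k$.
  Norms are taken in $L^p(\Prob)$. Let $B_0=\{(k,0)\}$ and, for
  $1\le i\le I_N+2$,
  \begin{equation*}
    B_i=\{k+2^{i-1},\dots,k+2^i-1\}\times\{0,\dots,2^{i-1}-1\}^n.
  \end{equation*}
  In particular $B_1=\{(k+1,0)\}$. Put $\omega_i=\omega(B_i)$ and
  $\alpha_i=\E[\omega_i\mid\cG]$, so that $A=\rho_k+\alpha_0$.

  Let $\Sigma_0=B_0\cup B_1$, and for $i\ge1$ let $\Sigma_i$ be the
  union of the layers that meet $B_i\cup B_{i+1}$. Let $\cH_i$ be
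  generated by the sites of $\Lambda_l\setminus\Sigma_i$, where
  $l=k+2^{i+2}$. Then $\cG\subset\cH_i$. Moreover $\omega_{i+2}$, and
  $\omega_{i-1}$ if $i\ge1$, are $\cH_i$-measurable. We claim that
  \begin{equation}\label{eq:move}
    \norm{\E[\omega_i-\omega_{i+1}\mid\cH_i]}_2\le C2^ig_i,
    \qquad 0\le i\le I_N.
  \end{equation}
  Let $F$ be $\cH_i$-measurable, with $\E F=0$ and $\norm F_2\le1$. For
  a bond $b=\{x,x'\}\subset\Sigma_i$, the change of variables
  $\eta\mapsto\eta^b$ and \eqref{eq:chi2} give
  \begin{equation*}
    \abs{\E[F(\eta_x-\eta_{x'})]}
    =\tfrac12\abs{\E[F(\eta_x-\eta_{x'})(1-r_b^l)]}\le C(D_b^l)^{1/2}.
  \end{equation*}
  Let $\bar D_j$ be the largest $D^l_b$ among the bonds contained in
  $\Lambda_j$ but not in $\Lambda_{j-1}$. Translation invariance and
  \eqref{eq:superadd} imply $\sum_{j=k+1}^l\bar D_j\le2^ig_i^2$.

  Join $x\in B_i$ to $x'\in B_{i+1}$ by at most $n2^i$ steps inside the
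  layer of $x$, followed by longitudinal steps. For $i=0$ the path is a
  single longitudinal bond. All these paths lie in $\Sigma_i$. Sum the
  last inequality along the path and average over $x$ and $x'$. For
  $i\ge1$ the layer of $x$ is uniform among $2^{i-1}$ layers, so in all
  cases we get
  \begin{equation*}
    \abs{\E[F(\omega_i-\omega_{i+1})]}\le
    C\sum_{j=k+1}^l\bar D_j^{1/2}\le C2^ig_i.
  \end{equation*}
  This proves \eqref{eq:move}. It follows that
  $\norm{\alpha_i-\alpha_{i+1}}_2\le C2^ig_i$. The single bond estimate
  also holds with $F=1$, and so
  \begin{equation}\label{eq:neighbour}
    \abs{\rho_{k+1}-\rho_k}+\norm{\alpha_0-\alpha_1}_2\le
    C\min\{1,g_0\}\le C\eps.
  \end{equation}

  By Lemma~\ref{lem:conc}, each of $\abs{\omega_i}$ and
  $\abs{\alpha_i}$ is at most $C\ell2^{-i}$ plus a random variable of
  $L^2$ norm at most $N^{-5}$. They are also bounded by $1$. For
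  $I\le I_N$ write
  \begin{align*}
    \omega_0\omega_1&=\omega_I\omega_{I+1}+\sum_{i<I}\bigl[
    \omega_i(\omega_{i+1}-\omega_{i+2})+\omega_{i+2}(\omega_i-\omega_{i+1})\bigr],\\
    \alpha_0^2&=\alpha_I^2+\sum_{i<I}(\alpha_i+\alpha_{i+1})(\alpha_i-\alpha_{i+1}).
  \end{align*}
  Condition the two terms in square brackets first on $\cH_{i+1}$ and
  $\cH_i$ respectively, and then on $\cG$. The factor $2^i$ in
  \eqref{eq:move} is cancelled by the size of the other factor, and we
  find
  \begin{equation*}
    \norm{\E[\omega_0\omega_1\mid\cG]}_2+\norm{\alpha_0^2}_2\le
    C\ell^24^{-I}+C\ell\sum_{i\le I}g_i.
  \end{equation*}
  The left side is bounded and $I$ is arbitrary, so
  \begin{equation}\label{eq:quadratic}
    \norm{\E[\omega_0\omega_1\mid\cG]}_2+\norm{\alpha_0}_4^2\le C\eps.
  \end{equation}

  Let $\mathcal R=\E[j_k\mid\cG]-f(A)$. Expanding the current gives
  \begin{equation*}
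    \mathcal R=(A+q)(\rho_k-\rho_{k+1}+\alpha_0-\alpha_1)
    -\E[\omega_0\omega_1\mid\cG]+\alpha_0\alpha_1,
  \end{equation*}
  so $\norm{\mathcal R}_2\le C\eps$. Since
  $J_k=f(\rho_k)-\E\alpha_0^2+\E\mathcal R$, we have proved
  \eqref{eq:cl1}.

  Next define
  \begin{equation*}
    \iota_k=\E h\bigl(\E[\eta_{(k,0)}\mid\cF_{k-1}]\bigr)-h(\rho_k),\qquad
    \iota_k'=\E h(A)-h(\rho_k).
  \end{equation*}
  Enumerate the sites of layer $k$. By the chain rule for relative
  entropy, $S_k$ is the average over these sites $x$ of
  $\E h(\E[\eta_x\mid\cF_{k-1},\text{ earlier sites}])$. Jensen's
  inequality and translation invariance give
  \begin{equation}\label{eq:sandwich}
    0\le\iota_k\le S_k-h(\rho_k)\le\iota_k'\le C\E\alpha_0^2\le C\eps.
  \end{equation}
  Here and below, all arguments of $h$ lie in $[\delta,1-\delta]$ by
  Lemma~\ref{lem:facts}(iii). This proves \eqref{eq:cl2}.

  Put $\Psi(\rho,\alpha)=h(\rho+\alpha)-h(\rho)-h'(\rho)\alpha$. Then
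  $\iota'_k=\E\Psi(\rho_k,\alpha_0)$, and
  $\iota_{k+1}\ge\E\Psi(\rho_{k+1},\alpha_1)$ because
  $\cG\subset\cF_k$. The gradient of $\Psi$ is $\cO(\abs\alpha)$. Thus
  \eqref{eq:neighbour} and \eqref{eq:quadratic} yield
  $\iota_k'\le\iota_{k+1}+C\eps^{3/2}$. Together with
  \eqref{eq:sandwich} this shows that
  \begin{equation}\label{eq:layer}
    0\le\E h_c(A)-S_k^c\le\iota'_k-\iota_k\le
    \iota_{k+1}-\iota_k+C\eps^{3/2}.
  \end{equation}
  Finally, by the definitions of $Q^c_k$, $\psi_c$ and $\mathcal R$,
  \begin{equation*}
    Q^c_k-aS^c_k=\E\psi_c(A)+\E[\mathcal R\,h_c'(A)]
    +a\bigl(\E h_c(A)-S^c_k\bigr).
  \end{equation*}
  We have $\abs{\psi_c''(\rho)}+\abs{h_c'(\rho)}\le C\abs{\rho-c}$ and
  $\E\alpha_0=0$. By \eqref{eq:quadratic}, the first two terms on the
  right therefore add up to
  $\psi_c(\rho_k)+\cO(\abs{v_k}\eps+\eps^{3/2})$. As $\abs a\le1$,
  \eqref{eq:cl3} follows from \eqref{eq:layer}.
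\end{proof}

The errors $\eps_k$ are controlled by the entropy production in
weighted norms. The price for the weight is the fourth power of its
logarithmic derivative.

\begin{lemma}\label{lem:weight}
  Let $\theta_k>0$, and assume that
  $\chi_k=\log(\theta_k/\theta_{k-1})$ satisfies $\abs{\chi_k}\le1/4$.
  Then
  \begin{equation*}
    \sum_k\theta_k\eps_k^2\le
    C\ell^6\sum_k\theta_k\bigl(\sigma_k+\chi_k^4+N^{-2}\bigr).
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $I(k)$ be the largest $I\le I_N$ such that
  $\abs{\log(\theta_j/\theta_k)}\le1$ for $k\le j\le k+2^{I+2}$. Note
  that $I=0$ always qualifies. By \eqref{eq:epsdef},
  \begin{equation*}
    \eps_k^2\le C\ell^5\sum_{i\le I(k)}g_{k,i}^2+C\ell^416^{-I(k)}.
  \end{equation*}
  For each of the $\cO(\ell)$ values of $i$, changing the order of
  summation gives
  $\sum_{k:\,I(k)\ge i}\theta_kg_{k,i}^2\le C\sum_j\theta_j\sigma_j$.

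  If $I(k)=I_N$, then $16^{-I(k)}\le CN^{-2}$. If $I(k)=I<I_N$, let
  $j^*\le k+2^{I+3}$ be the first index after $k$ with
  $\abs{\log(\theta_{j^*}/\theta_k)}>1$. Then
  $\theta_j\ge e^{-2}\theta_k$ for $k<j\le j^*$, and H\"older's
  inequality gives $1\le(2^{I+3})^3\sum_{k<j\le j^*}\chi_j^4$. Hence
  \begin{equation*}
    \theta_k16^{-I}\le C2^{-I}\sum_{j=k+1}^{k+2^{I+3}}\theta_j\chi_j^4.
  \end{equation*}
  Summing over $k$, and then over $I$, completes the proof.
\end{proof}

Next we choose the weight with which \eqref{eq:balance} is tested. For
$1\le\tau\le N$ let
\begin{equation*}
  \phi(\zeta)=
  \begin{cases}
    \zeta^2/\tau,&\abs\zeta\le\tau,\\
    2\abs\zeta-\tau,&\abs\zeta>\tau.
  \end{cases}
\end{equation*}
Given $c$, a line $y(t)=y_0+at$ and $0<\beta\le1$, put
\begin{equation}\label{eq:theta}
  \begin{gathered}
    w(t,\xi)=W(t,\xi)-c\xi+f(c)t+\text{const},\qquad
    \phi_k=\phi(k-y(t)),\\
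    \theta_k=\exp\bigl(\beta(w(t,k)-\phi_k)\bigr),\qquad
    \kappa_k=(1+\phi_k)/\tau.
  \end{gathered}
\end{equation}
Since $\abs{w_\xi}\le1$, the weight decays exponentially in $\abs k$.
For the same reason, for any number $m$,
\begin{equation}\label{eq:clip}
  \pm w\le m+\frac{(\xi-y)^2}{4\tau}\ \text{ on }\R
  \quad\Longrightarrow\quad
  \pm w\le m+\tfrac12\phi(\xi-y)\ \text{ on }\R.
\end{equation}
We shall also use
\begin{equation}\label{eq:volume}
  \sum_ke^{-\beta\phi_k/8}\le C\bigl(\sqrt{\tau/\beta}+1/\beta\bigr).
\end{equation}
In sums over $k\in\Z$ we now omit the index.

\begin{lemma}\label{lem:energy}
  There is a constant $c_0>0$ such that, for
  $0<\beta\le\beta_0:=c_0\ell^{-6}$,
  \begin{gather}
    \frac d{dt}\sum\theta\le C\beta\sum\theta\,(v^2+\eps+\kappa),
    \label{eq:mass}\\
    \frac d{dt}\sum\theta S^c+\sum\theta\Bigl(\frac\beta4v^4+\beta_0\eps^2\Bigr)
    \le\frac C{\beta\tau^2}\sum\theta\,(1+\beta\phi)^2.\label{eq:energy}
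  \end{gather}
\end{lemma}

\begin{proof}
  Let $\nabla\theta_k=\theta_{k+1}-\theta_k$ and
  $\lambda_k=\eps_k+\kappa_k$. Since $f(\rho_k)=f(c)+av_k-v_k^2$, the
  estimate \eqref{eq:cl1} gives, at the point $k$,
  \begin{equation*}
    \nabla w=v_{k+1}=v_k+\cO(\eps_k),\qquad
    \dot w+a\nabla w=v_k^2+\cO(\eps_k).
  \end{equation*}
  Moreover $\abs{\phi'}\le2$, $\abs{\phi'}^2\le4\phi/\tau$ and
  $\abs{\phi''}\le2/\tau$. Therefore
  \begin{equation*}
    \abs{\nabla\phi_k}^2+\abs{\nabla\phi_{k-1}}^2+
    \abs{\nabla\phi_k-\nabla\phi_{k-1}}+|\dot\phi_k+a\nabla\phi_k|
    \le C\kappa_k.
  \end{equation*}
  Expanding the exponential we obtain
  \begin{align}
    \dot\theta+a\nabla\theta&=\beta\theta\bigl[v^2+\cO(\beta v^2+\lambda)\bigr],
    \label{eq:T1}\\
    \nabla\theta&=\beta\theta\bigl[v+\cO(\beta\abs v+\lambda^{1/2})\bigr],
    \label{eq:T2}\\
    \abs{\nabla\theta_k-\nabla\theta_{k-1}}&\le
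    C\beta\theta_k(v_k^2+\lambda_k).\label{eq:T3}
  \end{align}
  As $\sum\nabla\theta=0$, \eqref{eq:T1} implies \eqref{eq:mass}.

  By \eqref{eq:balance} and summation by parts,
  \begin{equation*}
    \frac d{dt}\sum\theta S^c+\sum\theta\sigma=
    \sum(\dot\theta+a\nabla\theta)S^c+\sum\nabla\theta\,(Q^c-aS^c).
  \end{equation*}
  Insert \eqref{eq:cl2} and \eqref{eq:cl3}. The telescoping term in
  \eqref{eq:cl3} is handled by \eqref{eq:T3}:
  \begin{equation*}
    \sum_k\abs{\nabla\theta_k}(\iota_{k+1}-\iota_k)=
    \sum_k\bigl(\abs{\nabla\theta_{k-1}}-\abs{\nabla\theta_k}\bigr)\iota_k
    \le C\beta\sum\theta\,(v^2+\lambda)\lambda.
  \end{equation*}
  Since $h_c=\cO(v^2)$ and $\psi_c=\cO(\abs v^3)$, we conclude from
  \eqref{eq:T1} and \eqref{eq:T2} that
  \begin{align*}
    \frac d{dt}\sum\theta S^c+\sum\theta\sigma
    &\le\beta\sum\theta\bigl(v^2h_c(\rho)+v\psi_c(\rho)\bigr)\\
    &\quad+C\beta\sum\theta\bigl(\beta v^4+\abs v^3\lambda^{1/2}+v^2\lambda
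    +\abs v\lambda^{3/2}+\lambda^2\bigr).
  \end{align*}
  The leading term is negative. Indeed, as functions of $v=\rho-c$,
  \begin{equation*}
    (vh_c+\psi_c)'=h_c-vh_c'=-\int_0^v\zeta\,h''(c+\zeta)\,d\zeta\le-2v^2,
  \end{equation*}
  and so $v^2h_c+v\psi_c\le-\frac23v^4$. For small $\beta$, Young's
  inequality now gives
  \begin{equation*}
    \frac d{dt}\sum\theta S^c+\sum\theta\sigma+\frac\beta2\sum\theta v^4
    \le C\beta\sum\theta\,(\eps^2+\kappa^2).
  \end{equation*}

  For our weight, $\chi_k=\beta(v_k-\nabla\phi_{k-1})$ and
  $\abs{\chi_k}\le3\beta$. By Lemma~\ref{lem:weight} there is $c_1>0$
  with
  \begin{equation*}
    \sum\theta\sigma\ge c_1\ell^{-6}\sum\theta\eps^2
    -C\beta^4\sum\theta\,(v^4+\kappa^2)-N^{-2}\sum\theta.
  \end{equation*}
  If $c_0$ is small enough, the last two inequalities bound the left
  side of \eqref{eq:energy} by $C\sum\theta(\beta\kappa^2+N^{-2})$.
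  Since $\beta\le1$ and $\tau\le N$, this proves \eqref{eq:energy}.
\end{proof}

We use Lemma~\ref{lem:energy} twice, once for each sign of $W-U$. Fix a
point $(t,\xi_0)$ with $0<t\le N$, and let $s<t$ be the running time.
Set
\begin{equation*}
  \Phi(s,\xi)=\frac{(\xi-\xi_0+t-s)^2}{4(t-s)},\qquad\text{so that}\qquad
  U(t,\xi_0)=\max_\xi\,(W-\Phi)(0,\xi).
\end{equation*}
For any $c$ we have $\Phi_\xi=c$ on the line $y(s)=\xi_0-f'(c)(t-s)$,
and
\begin{equation}\label{eq:Phi}
  \Phi(s,\xi)=c(\xi-\xi_0)+f(c)(t-s)+\frac{(\xi-y(s))^2}{4(t-s)}.
\end{equation}
All slopes of $W(s,\cdot)$ lie in $[\delta,1-\delta]$. Hence so does
$\Phi_\xi$ at any maximum point of $(W-\Phi)(s,\cdot)$.

\begin{lemma}\label{lem:upper}
  $W(t,\xi_0)\le U(t,\xi_0)+C\ell^{10}$.
\end{lemma}

\begin{proof}
  We may assume $t>1$. Let $m(s)=\max_\xi(W-\Phi)(s,\xi)$. Then
  $m(0)=U(t,\xi_0)$. Since $\Phi(t-1,\xi_0-1)=0$, we also have
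  $W(t,\xi_0)\le m(t-1)+C$. We claim that
  \begin{equation}\label{eq:step}
    m(s_2)\le m(s_1)+C\ell^7
  \end{equation}
  whenever $0\le s_1<s_2\le t-1$ and $s_2-s_1\le(t-s_2)/\ell^2$. The
  lemma follows, because $\cO(\ell^3)$ such steps cover $[0,t-1]$.

  Let $m^*$ be the maximum of $W-\Phi$ over $[s_1,s_2]\times\R$,
  attained at $(s^*,\xi^*)$. Put $c=\Phi_\xi(s^*,\xi^*)$, so that
  $y(s^*)=\xi^*$. In \eqref{eq:theta} take
  \begin{equation*}
    \tau=t-s_2,\qquad\beta=\beta_0,\qquad w=W-c(\xi-\xi_0)-f(c)(t-s).
  \end{equation*}
  By \eqref{eq:Phi} and \eqref{eq:clip},
  \begin{equation}\label{eq:thetabound}
    \theta_k(s)\le e^{\beta m(s)}e^{-\beta\phi_k/2}
    \quad\text{for }s\in[s_1,s_2].
  \end{equation}

  Consider $\mathcal E=\sum\theta\,(1+\beta\tau S^c)$, and recall that
  $0\le S^c\le C$ by \eqref{eq:cl2}. In \eqref{eq:mass} we estimate
  \begin{equation*}
    C\beta(v^2+\eps)\le
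    \beta\tau\Bigl(\frac\beta4v^4+\beta\eps^2\Bigr)+\frac{C'}\tau.
  \end{equation*}
  Adding $\beta\tau$ times \eqref{eq:energy} gives
  \begin{equation*}
    \dot{\mathcal E}\le\frac C\tau\sum\theta\,(1+\beta\phi)^2
    \le\frac{C\ell^2}\tau\mathcal E+\frac C{\tau N}e^{\beta m^*}.
  \end{equation*}
  For the last step, split the sum at $\beta\phi=8\ell$. By
  \eqref{eq:thetabound}, the terms beyond this level are at most
  $CN^{-2}e^{\beta m^*}e^{-\beta\phi/8}$, and the right side of
  \eqref{eq:volume} is at most $CN$.

  The same two bounds give $\mathcal E(s_1)\le CN^2e^{\beta m(s_1)}$.
  Looking at the integer nearest to $\xi^*$, we see that
  $e^{\beta m^*}\le C\mathcal E(s^*)$. Since $s^*-s_1\le\tau/\ell^2$,
  Gronwall's inequality yields
  \begin{equation*}
    e^{\beta m^*}\le CN^2e^{\beta m(s_1)}+CN^{-1}e^{\beta m^*}.
  \end{equation*}
  For large $N$ the last term is absorbed. Thus
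  $m^*\le m(s_1)+C\ell/\beta_0$, which proves \eqref{eq:step}.
\end{proof}

For the opposite inequality we introduce
\begin{equation*}
  M=\max\Bigl\{\beta_0^{-1},\ \sup_{[0,N]\times\R}\abs{W-U}\Bigr\}.
\end{equation*}
This number is finite, since $W$ and $U$ are Lipschitz and agree at
time zero.

\begin{lemma}\label{lem:lower}
  $W(t,\xi_0)\ge U(t,\xi_0)-C\ell^4M^{4/5}$.
\end{lemma}

\begin{proof}
  Put $\tau_1=M^{4/5}$. We may assume $t>4\tau_1$. Let $y_0$ maximize
  $(W-\Phi)(0,\cdot)$ and set $c=\Phi_\xi(0,y_0)$, so that $y(0)=y_0$.
  Define
  \begin{equation*}
    \Pi(s,\xi)=U(t,\xi_0)+c(\xi-\xi_0)+f(c)(t-s),\qquad w=W-\Pi.
  \end{equation*}
  Then $w(0,y_0)=0$ and $w(t,\xi_0)=(W-U)(t,\xi_0)$. For $0<s<t$,
  \begin{equation*}
    -\frac{(\xi-y(s))^2}{4s}\le(U-\Pi)(s,\xi)\le\frac{(\xi-y(s))^2}{4(t-s)}.
  \end{equation*}
  The first inequality is obtained by taking $\xi'=y_0$ in
  \eqref{eq:hopflax}. The second follows from \eqref{eq:Phi} and the
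  semigroup property $U(t,\xi_0)\ge(U-\Phi)(s,\xi)$. With
  $r(s)=\min\{s,t-s\}^{1/2}$ we get
  \begin{equation}\label{eq:flat}
    \abs{w(s,\xi)}\le M+\frac{(\xi-y(s))^2}{4r(s)^2}.
  \end{equation}

  Let $s_0\in[2\tau_1,t-2\tau_1]$ and $\tau=r(s_0)^2/2\ge\tau_1$. On
  $[s_0-\tau,s_0+\tau]$ we have $\tau\le r^2\le3\tau$. Use
  \eqref{eq:theta} on this interval, now with $\beta=1/M\le\beta_0$. By
  \eqref{eq:flat} and \eqref{eq:clip}, $\theta\le Ce^{-\beta\phi/2}$
  everywhere, and $\theta_k\ge1/C$ when $\abs{k-y}\le3\sqrt\tau$.

  Multiply \eqref{eq:energy} by $\varphi(s)=(s-s_0+\tau)^2/\tau^2$ and
  integrate over $[s_0-\tau,s_0+\tau]$. The boundary term can be
  dropped because $S^c\ge0$. From \eqref{eq:cl2} and
  $\varphi'=2\sqrt\varphi/\tau$ we have
  \begin{equation*}
    \varphi'S^c\le C\varphi'(v^2+\eps)\le
    \varphi\Bigl(\frac\beta4v^4+\frac{\beta_0}2\eps^2\Bigr)
    +\frac C{\beta\tau^2}.
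  \end{equation*}
  Using \eqref{eq:volume} we arrive at
  \begin{equation*}
    \beta_0\int_{s_0}^{s_0+\tau}\sum_{\abs{k-y}\le3\sqrt\tau}\eps_k^2\,ds
    \le\frac{CM}\tau\bigl(\sqrt{M\tau}+M\bigr).
  \end{equation*}
  By the Cauchy--Schwarz inequality and $\tau\ge M^{4/5}$,
  \begin{equation}\label{eq:cell}
    \frac1{\sqrt\tau}\int_{s_0}^{s_0+\tau}
    \sum_{\abs{k-y}\le3\sqrt\tau}\eps_k\,ds
    \le C\ell^3\bigl(M^{3/4}+M\tau^{-1/4}\bigr)\le C\ell^3M^{4/5}.
  \end{equation}

  By \eqref{eq:cl1}, for $k-1<\xi<k$ we have
  $w_s+aw_\xi\ge w_\xi^2-C(\eps_{k-1}+\eps_k)$. Consider the average
  \begin{equation*}
    \bar w(s)=\frac12\int_{-1}^1w\bigl(s,y(s)+\zeta r(s)\bigr)\,d\zeta.
  \end{equation*}
  Since $w_\xi^2+\zeta r'w_\xi\ge-(r')^2/4=-1/(16r^2)$, for almost all
  $s\in[s_0,s_0+\tau]$ it satisfies
  \begin{equation*}
    \bar w'(s)\ge-\frac1{16\tau}-
    \frac C{\sqrt\tau}\sum_{\abs{k-y}\le3\sqrt\tau}\eps_k.
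  \end{equation*}
  The interval $[2\tau_1,t-2\tau_1]$ is covered by $\cO(\ell)$
  intervals of the form $[s_0,s_0+\tau]$. So \eqref{eq:cell} gives
  \begin{equation*}
    \bar w(t-2\tau_1)\ge\bar w(2\tau_1)-C\ell^4M^{4/5}.
  \end{equation*}
  As $w$ is Lipschitz, these two values of $\bar w$ are within
  $C\tau_1$ of $w(t,\xi_0)$ and $w(0,y_0)=0$ respectively.
\end{proof}

Lemmas~\ref{lem:upper} and \ref{lem:lower} show that
$M\le C\ell^{10}+C\ell^4M^{4/5}$, and hence $M\le C\ell^{20}$. For
bounded $N$ this estimate is trivial.

The constant depends neither on $\Gamma$ nor on the set where
$\rho_k(0)\ne\rho_*$. By the construction from Poisson clocks, the
influence of distant sites on a local function at a fixed time tends to
zero with their distance. We may therefore let the side of $\Gamma$
tend to infinity, and then approximate an arbitrary initial sequence by
sequences which are constant far away. We record the outcome.

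\begin{lemma}\label{lem:planar}
  Consider the process on $\Z^d$, $d\ge5$, with independent initial
  variables and $\rho_{(k,z)}(0)=\rho_k(0)\in[\delta,1-\delta]$. Then,
  for all $t\ge0$,
  \begin{equation*}
    \sup_{\xi\in\R}\abs{W(t,\xi)-U(t,\xi)}\le C\log^{20}(3+t).
  \end{equation*}
\end{lemma}

We now turn to general data satisfying \eqref{eq:data}, and allow the
constants to depend on $T$ and $u_0$. We stay in lattice units, with
$t\le TN$. Since $\rho_x(0)$ is a cell average of $u_0$,
\begin{equation}\label{eq:bv}
  \sum_x\abs{\rho_{x+x'}(0)-\rho_x(0)}\le N^{d-1}\abs{x'}\,\abs{u_0}_{BV}
  \quad\text{for }x'\in\Z^d.
\end{equation}

For $z\in\Z^n$, let $\rho^z_k(t)$ be the mean density of the planar
process which starts from the sequence $\rho_{(k,z)}(0)$ on
\emph{every} line. Compare this process with the original one on the
line $z$ by \eqref{eq:contraction}, and sum over $z$. By \eqref{eq:bv},
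\begin{equation}\label{eq:reduction}
  \sum_{k,z}\abs{\rho_{(k,z)}(t)-\rho^z_k(t)}\le
  CN^{d-1}\sum_{z'}\abs{z'}p_t(z')\le CN^{d-1/2}.
\end{equation}

View $\rho^z(t)$ as a step function on $\R$. Let $u^z$ be the
one-dimensional entropy solution with initial value $\rho^z(0)$, and
let $V_z$ be the total variation of $\rho^z(0)$. The function
$\rho^z(t)-u^z(t)$ has variation at most $2V_z$. By
Lemma~\ref{lem:planar}, its average over any interval of length $L$ is
at most $C\ell^{20}/L$ in modulus. Comparing the function with its
moving average, we find for any interval $\mathcal I$ that
\begin{equation*}
  \int_{\mathcal I}\abs{\rho^z(t)-u^z(t)}\,d\xi\le
  2LV_z+C\abs{\mathcal I}\frac{\ell^{20}}L.
\end{equation*}
Take $\mathcal I=[-C_1N,C_1N]$ with $C_1$ large. Outside $\mathcal I$
we have $u^z(t)=\rho_*$. The integral of $\abs{\rho^z(t)-\rho_*}$ there
is $\cO(1)$, as one sees by coupling with the stationary process and
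using Lemma~\ref{lem:facts}(i) and translation invariance.

For all but $\cO(N^{d-1})$ values of $z$ we have $\rho^z=u^z=\rho_*$.
Moreover $\sum_zV_z\le CN^{d-1}$ by \eqref{eq:bv}. Hence
\begin{equation}\label{eq:final}
  \sum_z\norm{\rho^z(t)-u^z(t)}_{L^1(\R)}\le
  CN^{d-1}\Bigl(1+L+\frac{N\ell^{20}}L\Bigr).
\end{equation}
After rescaling, the functions $u^z$ make up the entropy solution of
\eqref{eq:main} whose data are the cell averages of $u_0$. By
Theorem~\ref{thm:entropy} it is within $C/N$ of $u$ in $L^1$. Choose
$L=N^{1/2}\ell^{10}$, add \eqref{eq:reduction} and \eqref{eq:final},
and divide by $N^d$. This gives the first estimate of the main theorem.

For the second, note that $u_N(t)$ has bounded variation uniformly in
$N$, so that $\norm{\E\hat u_N(t)-u_N(t)}_{L^1}\le CN^{-1/2}$. Apply
Lemma~\ref{lem:conc}, with $N$ replaced by $(T+1)N$, to each of the
$\cO(N^{d/2})$ cubes whose rescaled image meets $\Omega$. With
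probability at least $1-N^{-10}$ we get
$\abs{\hat u_N(t)-\E\hat u_N(t)}\le C\ell N^{-1/2}$ on $\Omega$. The
main theorem is proved.

\begin{proof}[Proof of the main corollary]
  The function $N^{-1}W(Nt,N\xi_1)$ is a primitive of $u_N(t)$. By
  Lemma~\ref{lem:planar} it is within $CN^{-1}\log^{20}N$ of
  $N^{-1}U(Nt,N\xi_1)$. The latter function is given by
  \eqref{eq:hopflax}, with an initial value that is within $1/N$ of a
  primitive of $u_0$. Since \eqref{eq:hopflax} is a contraction in the
  supremum norm, it remains within $1/N$ of a primitive of $u(t)$.
\end{proof}

\section{An example}\label{sec:example}
To check that the exponent in the main theorem is the right one,
consider
\begin{equation*}
  u_0=\tfrac13+\tfrac13\,\mathbf 1_{(0,1]^d}.
\end{equation*}
The entropy solution equals $1/3$ on every line parallel to $e_1$ which
misses the cube. The particle system, however, leaks mass onto these
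lines.

In lattice units, let
\begin{equation*}
  \mu(t,z)=\sum_k\bigl(\rho_{(k,z)}(t)-\tfrac13\bigr)
\end{equation*}
be the excess mass on line $z$. Longitudinal jumps do not change it,
and the transversal current is a discrete gradient. So $\mu$ solves the
discrete heat equation exactly:
\begin{equation*}
  \mu(t,\cdot)=p_t*\mu(0,\cdot),\qquad
  \mu(0,\cdot)=\tfrac N3\,\mathbf 1_{\{1,\dots,N\}^n}.
\end{equation*}
Let $Y_t$ be one coordinate of the walk with kernel $p_t$, started at
$0$. It has variance $2\gamma t$. Counting only the mass which has left
through one transversal face of the cube, we obtain
\begin{equation*}
  \norm{u_N(t)-u(t)}_{L^1(\R^d)}\ge\frac1{3N}\sum_{i=1}^N\Prob(Y_{Nt}\ge i).
\end{equation*}
By the central limit theorem, for every $t>0$,
\begin{equation*}
  \liminf_{N\to\infty}N^{1/2}\norm{u_N(t)-u(t)}_{L^1(\R^d)}\ge
  \frac13\sqrt{\frac{\gamma t}\pi}>0.
\end{equation*}
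Thus the exponent $1/2$ cannot be increased. We have made no attempt to
optimize the powers of the logarithm.

\begin{thebibliography}{99}

\bibitem{AV} E.~D. Andjel and M.~E. Vares.
\newblock Hydrodynamic equations for attractive particle systems on $\Z$.
\newblock {\em J. Stat. Phys.}, 47:265--288, 1987.

\bibitem{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar, and E.~Saada.
\newblock Euler hydrodynamics of one-dimensional attractive particle systems.
\newblock {\em Ann. Probab.}, 34:1339--1369, 2006.

\bibitem{BS} M.~Bal\'azs and T.~Sepp\"al\"ainen.
\newblock Order of current variance and diffusivity in the asymmetric simple
  exclusion process.
\newblock {\em Ann. of Math.}, 171:1237--1265, 2010.

\bibitem{CD} L.-P. Chaintron and S.~Daudin.
\newblock Optimal rate of convergence in the vanishing viscosity for quadratic
  Hamilton--Jacobi equations.
\newblock arXiv:2502.09103, 2025.

\bibitem{DOW} C.~De~Lellis, F.~Otto, and M.~Westdickenberg.
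\newblock Minimal entropy conditions for Burgers equation.
\newblock {\em Quart. Appl. Math.}, 62:687--700, 2004.

\bibitem{EMY} R.~Esposito, R.~Marra, and H.-T. Yau.
\newblock Diffusive limit of asymmetric simple exclusion.
\newblock {\em Rev. Math. Phys.}, 6:1233--1267, 1994.

\bibitem{Evans} L.~C. Evans.
\newblock {\em Partial Differential Equations}.
\newblock American Mathematical Society, second edition, 2010.

\bibitem{FF} P.~A. Ferrari and L.~R.~G. Fontes.
\newblock Shock fluctuations in the asymmetric simple exclusion process.
\newblock {\em Probab. Theory Related Fields}, 99:305--319, 1994.

\bibitem{Fritz} J.~Fritz.
\newblock On the diffusive nature of entropy flow in infinite systems: remarks
  to a paper by Guo--Papanicolau--Varadhan.
\newblock {\em Comm. Math. Phys.}, 133:331--352, 1990.

\bibitem{GJ} P.~Gon\c{c}alves and M.~Jara.
\newblock Nonlinear fluctuations of weakly asymmetric interacting particle
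  systems.
\newblock {\em Arch. Ration. Mech. Anal.}, 212:597--644, 2014.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan.
\newblock Nonlinear diffusion limit for a system with nearest neighbor
  interactions.
\newblock {\em Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{JM} M.~Jara and O.~Menezes.
\newblock Non-equilibrium fluctuations of interacting particle systems.
\newblock arXiv:1810.09526, 2018.

\bibitem{Johansson} K.~Johansson.
\newblock Shape fluctuations and random matrices.
\newblock {\em Comm. Math. Phys.}, 209:437--476, 2000.

\bibitem{KL} C.~Kipnis and C.~Landim.
\newblock {\em Scaling Limits of Interacting Particle Systems}.
\newblock Springer, 1999.

\bibitem{Kruzkov} S.~N. Kru\v{z}kov.
\newblock First order quasilinear equations in several independent variables.
\newblock {\em Mat. Sb.}, 81:228--255, 1970.

\bibitem{Kuznetsov} N.~N. Kuznetsov.
\newblock Accuracy of some approximate methods for computing the weak solutions
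  of a first-order quasi-linear equation.
\newblock {\em USSR Comput. Math. Math. Phys.}, 16(6):105--119, 1976.

\bibitem{LO} X.~Lamy and F.~Otto.
\newblock On the regularity of weak solutions to Burgers' equation with finite
  entropy production.
\newblock {\em Calc. Var. Partial Differential Equations}, 57:94, 2018.

\bibitem{LOY} C.~Landim, S.~Olla, and H.-T. Yau.
\newblock First-order correction for the hydrodynamic limit of asymmetric simple
  exclusion processes in dimension $d\ge3$.
\newblock {\em Comm. Pure Appl. Math.}, 50:149--203, 1997.

\bibitem{Liggett} T.~M. Liggett.
\newblock {\em Interacting Particle Systems}.
\newblock Springer, 1985.

\bibitem{MMM} D.~Marahrens, A.~Menegaki, and C.~Mouhot.
\newblock A consistency-stability approach to scaling limits of zero-range
  processes.
\newblock arXiv:2412.16714, 2024.

\bibitem{McDiarmid} C.~McDiarmid.
\newblock On the method of bounded differences.
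\newblock In {\em Surveys in Combinatorics}, pages 148--188. Cambridge
  University Press, 1989.

\bibitem{NT} H.~Nessyahu and E.~Tadmor.
\newblock The convergence rate of approximate solutions for nonlinear scalar
  conservation laws.
\newblock {\em SIAM J. Numer. Anal.}, 29:1505--1519, 1992.

\bibitem{Panov} E.~Yu. Panov.
\newblock Uniqueness of the solution of the Cauchy problem for a first order
  quasilinear equation with one admissible strictly convex entropy.
\newblock {\em Math. Notes}, 55:517--525, 1994.

\bibitem{Reza} F.~Rezakhanlou.
\newblock Hydrodynamic limit for attractive particle systems on $\Z^d$.
\newblock {\em Comm. Math. Phys.}, 140:417--448, 1991.

\bibitem{Rost} H.~Rost.
\newblock Non-equilibrium behaviour of a many particle process: density profile
  and local equilibria.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 58:41--53, 1981.

\bibitem{vdG} S.~van~de Geer.
\newblock Exponential inequalities for martingales, with application to maximum
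  likelihood estimation for counting processes.
\newblock {\em Ann. Statist.}, 23:1779--1801, 1995.

\bibitem{Yau} H.-T. Yau.
\newblock Relative entropy and hydrodynamics of Ginzburg--Landau models.
\newblock {\em Lett. Math. Phys.}, 22:63--80, 1991.

\end{thebibliography}

\end{document}
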